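\documentclass[10pt,a4paper]{amsart}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb,esint,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\av}[2]{\langle #1\rangle_{#2}}
\newcommand{\lav}[2]{\langle #1\rangle^{\log}_{#2}}
\newcommand{\data}{\mathtt{data}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\title[The Monge--Amp\`ere Equation with Muckenhoupt Densities]{Regularity Estimates for the Monge--Amp\`ere Equation with Muckenhoupt Densities}
\author{Claude}
\date{Autonomous unpublished manuscript}

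\begin{document}

\begin{abstract}
We consider the Monge--Amp\`ere equation $\det D^2u=f$ with zero boundary values, where the density may vanish or blow up and is controlled only on Euclidean balls. We first prove that $u\in C^{1,\alpha}_{\rm loc}$ for every Muckenhoupt $A_\infty$ density. Such a density need not be doubling on convex sets, and the solution need not be strictly convex. We then prove that $u\in W^{2,q}_{\rm loc}$ if the ordinary BMO seminorm of $\log f$ is at most $\kappa(n)/q$. The order $1/q$ is optimal. In particular, Caffarelli's $W^{2,q}$ theorem holds for all $q<\infty$ when $\log f\in\mathrm{VMO}$.
\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the interior regularity of convex solutions to the Monge--Amp\`ere equation with a degenerate or singular density. The problem is
\begin{equation}\label{main.eq}
\left\{\begin{aligned}
\det D^2u&=f&&\text{in }\Omega,\\
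u&=0&&\text{on }\partial\Omega,
\end{aligned}\right.
\end{equation}
where $\Omega\subset\R^n$, $n\ge2$, is a bounded convex domain and $f\ge0$ satisfies $f,\log f\in L^1_{\rm loc}(\Omega)$. We write $d\mu=f\,dx$. The arithmetic and logarithmic means of $f$ over a ball $B$ are
\[
\av fB=\fint_Bf\,dx,\qquad \lav fB=\exp\av{\log f}B .
\]

For linear equations, the classes of rough data that still give regularity are described by averages over balls. Muckenhoupt weights give H\"older continuity \cite{FKS}, and VMO coefficients give $W^{2,q}$ estimates \cite{CFL}. Balci, Diening, Giova and Passarelli di Napoli \cite{BDGP} showed that a degenerate weight is compatible with $L^q$ gradient estimates, also for equations of $p$-Laplace type, if its logarithm has BMO seminorm at most $\kappa/q$. Byun, Li and Youn \cite{BLY} recently carried this condition over to problems with measure data.

For \eqref{main.eq}, the known conditions involve the sections of $u$, that is, the sets on which $u$ lies below an affine function. Caffarelli \cite{C90a,C91} proved strict convexity and $C^{1,\alpha}$ regularity when $f$ is bounded away from zero and infinity, and more generally when $\mu(S)\le c\,\mu(\frac12S)$ for all sections $S$. This doubling condition is equivalent to the engulfing property of sections \cite{GH,FM}. It can be checked without knowing $u$ if $\mu$ is doubling on all convex sets, or on all ellipsoids as in the work of Jhaveri and Savin \cite{JS} on optimal transport.

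The theory of second derivatives has the same feature. Caffarelli \cite{C90b} obtained $W^{2,q}$ estimates when $f$ is uniformly close to a positive constant, and hence for all $q$ when $f$ is positive and continuous. Huang \cite{H} allowed discontinuous densities, bounded away from zero and infinity, whose mean oscillation vanishes on the sections of $u$. Two-sided bounds alone give $W^{2,1+\e}$ regularity \cite{DF,DFS,Sch} but not $W^{2,q}$ regularity for large $q$ \cite{W}. The optimal exponent in the plane was recently found by Lu, Yan, Yu and Zhou \cite{LYYZ}. Without the lower bound even $W^{2,1}$ regularity can fail \cite{M}. The recent estimates for the complex Monge--Amp\`ere and $k$-Hessian equations in \cite{LWZ,L} concern positive continuous densities.

Sections may be arbitrarily eccentric, and conditions on balls give no uniform control of $f$ on long thin sets. This raises the question whether Caffarelli's two theorems remain true under the usual Euclidean hypotheses of the linear theory. To our knowledge this was not known, even for the $W^{2,q}$ estimate with a VMO density bounded away from zero and infinity. We show that both theorems do remain true.

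Given $R_0>0$, call a ball $B$ \emph{admissible} if $\overline B\subset\Omega$ and its radius is at most $R_0$. Taking suprema over admissible balls, we set
\[
[f]_{A_\infty,R_0}:=\sup_B\frac{\av fB}{\lav fB},\qquad
[\log f]_{\mathrm{BMO}_{R_0}}:=\sup_B\fint_B\bigl|\log f-\av{\log f}B\bigr|\,dx .
\]
The first quantity is the $A_\infty$ constant in the form given by Hru\v s\v cev \cite{Hr}. It is finite for every Muckenhoupt $A_p$ weight. Solutions are understood as follows.

\begin{defi}
A convex function $u\in C(\overline\Omega)$ is an Alexandrov solution to \eqref{main.eq} if $u=0$ on $\partial\Omega$ and $|\partial u(E)|=\mu(E)$ for every Borel set $E\subset\Omega$.
\end{defi}

In the quantitative statements we assume that
\begin{equation}\label{Lambda}
\int_\Omega\bigl(f+|\log f|\bigr)\,dx\le\Lambda,
\end{equation}
and for $\Omega'\Subset\Omega$ we abbreviate $\data=(n,R_0,\Lambda,\diam\Omega,\dist(\Omega',\partial\Omega))$. Our first result needs no smallness condition.

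\begin{theo}\label{thm.A}
Let $u$ be an Alexandrov solution to \eqref{main.eq}. If $[f]_{A_\infty,R_0}\le K$ for some $R_0>0$, then $u\in C^{1,\alpha}_{\rm loc}(\Omega)$ with $\alpha=\alpha(n,K)\in(0,1)$. Under \eqref{Lambda}, we have $\|u\|_{C^{1,\alpha}(\Omega')}\le c(K,\data)$ for every $\Omega'\Subset\Omega$.
\end{theo}

The second result is a Calder\'on--Zygmund estimate under the log-BMO condition of \cite{BDGP,BLY}.

\begin{theo}\label{thm.B}
There is a constant $\kappa=\kappa(n)>0$ with the following property. Let $1<q<\infty$ and let $u$ be an Alexandrov solution to \eqref{main.eq}. If
\[
[\log f]_{\mathrm{BMO}_{R_0}}\le\frac\kappa q
\]
for some $R_0>0$, then $u\in W^{2,q}_{\rm loc}(\Omega)$. Under \eqref{Lambda}, we have $\|u\|_{W^{2,q}(\Omega')}\le c(q,\data)$ for every $\Omega'\Subset\Omega$.
\end{theo}

\begin{coro}\label{coro}
\begin{enumerate}[(a)]
\item If $\log f\in\mathrm{VMO}_{\rm loc}(\Omega)$, then every Alexandrov solution to \eqref{main.eq} belongs to $W^{2,q}_{\rm loc}(\Omega)$ for all $q<\infty$.
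\item On the flat torus, the quadratic optimal transport map from an $A_\infty$ probability density to a probability density bounded away from zero and infinity is H\"older continuous.
\item If the surface area measure of a convex body in $\R^{n+1}$ has an $A_\infty$ density on the sphere, then its support function is $C^{1,\alpha}$ on the sphere for some $\alpha>0$. In particular, the body is strictly convex.
\end{enumerate}
\end{coro}

\begin{rem}
The following examples describe the scope of the theorems. Write $x=(x',x_n)$, and let $d$ be the distance to the segment $\Sigma=\{0\}\times[-1,1]$.

(i) On every ball, $\sup_B\log d\le\av{\log d}B+c(n)$. Hence, for $a>0$, the density $f=d^a$ is in $A_\infty$ and $[\log f]_{\rm BMO}\le c(n)a$. On the ellipsoids $E_s=\{|x'|^2/s^2+x_n^2/4<1\}$, however, $\mu(E_s)/\mu(\frac12E_s)\to\infty$ as $s\to0$. So the hypotheses of neither theorem imply doubling on ellipsoids.

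(ii) Strict convexity, which is the first step in \cite{C90a,C91}, can fail in Theorem~\ref{thm.A}. Let $h=(9-x_n^2)^{-1}$, $u=h|x'|^2+(|x_n|-1)_+^4-1$ and $\Omega=\{|x_n|<2,\ u<0\}$. Then $u$ is convex and is constant on $\Sigma$, while
\[
\det D^2u=(2h)^{n-1}\bigl(2h^2|x'|^2+12(|x_n|-1)_+^2\bigr)
\]
is comparable to $d^2$.

(iii) For $0<a<1$, the function $u=|x|^{2-a}-1$ solves \eqref{main.eq} in $B_1$ with $f=c(n,a)|x|^{-na}\in A_\infty$. Here $[\log f]_{\rm BMO}\le c(n)a$, the best H\"older exponent of $Du$ is $1-a$, and $D^2u\notin L^{n/a}_{\rm loc}$. Thus $\alpha$ must depend on $K$, and the order $1/q$ in Theorem~\ref{thm.B} cannot be improved.
\end{rem}

The proofs start from the scheme of \cite{BLY,BDGP}. There the weight is frozen at its logarithmic mean, the John--Nirenberg inequality controls the error, and in \cite{BLY} the super-level sets are estimated on exit-time balls, a device going back to \cite{AM}. The logarithmic mean suits \eqref{main.eq} because $\log\det$ is concave: the average of $u$ over balls is a subsolution with density $\lav fB$. We compare $u$ with such averages on a whole super-level set at once, using only the total Monge--Amp\`ere mass of that set. No covering by sections is needed.

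Three further ingredients are adapted from earlier work. The use of $-u$ as a cut-off function is due to Pogorelov \cite{P}. Measuring the contact set of a difference of convex functions is an idea of Caffarelli \cite{C90b}. Optimizing penalized averages over the radius is modelled on the Kiselman--Demailly regularization in pluripotential theory; see \cite{DDGHKZ}. Our argument uses the logarithmic mean in an essential way, and it does not decide whether Theorem~\ref{thm.A} holds for every measure that is doubling on balls.

Section~2 contains the reduction to smooth solutions and the auxiliary lemmas. Theorem~\ref{thm.A} is proved in Section~3. Section~4 introduces the exit radius and gives the comparison estimate for second derivatives. Section~5 combines it with a covering argument to prove Theorem~\ref{thm.B}, and ends with the proof of Corollary~\ref{coro}.

\section{Preliminaries}

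We write $B_r(x)$ for an open ball, $B_r=B_r(0)$, and $tB$ for the concentric dilate of $B$. The letter $c$ stands for positive constants whose dependence is specified in each section. The Hardy--Littlewood maximal operator is denoted by $\mathcal M$. For the basic theory of Alexandrov solutions we refer to \cite[Chapter 2]{F}.

\begin{lem}\label{lem.red}
It suffices to prove the two estimates in Theorems~\ref{thm.A} and~\ref{thm.B} when $u$ is smooth near $\overline\Omega$, $D^2u>0$, and $\zeta:=-u$ satisfies
\begin{equation}\label{norm}
|D\zeta|\le1\ \text{ and }\ \zeta\le\min\{1,R_0\}\quad\text{in }\Omega,\qquad \zeta\ge h_0\quad\text{in }\Omega',
\end{equation}
with constants that are also allowed to depend on $h_0>0$.
\end{lem}

\begin{proof}
The sets $\{u<-h\}\Subset\Omega$, $h>0$, exhaust $\Omega$, and \eqref{Lambda} holds on each of them for some $\Lambda$. So the qualitative statements follow from the estimates, and we assume \eqref{Lambda}.

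Take smooth uniformly convex domains $\Omega_k\Subset\Omega$ increasing to $\Omega$, and standard mollifiers $\eta_k$ of radius less than $\frac12\dist(\Omega_k,\partial\Omega)$. Put $f_k=\exp(\eta_k*\log f)$. The BMO seminorm of $\log f_k$ in $\Omega_k$ does not exceed that of $\log f$. By Jensen's inequality,
\[
\fint_B\exp\int\eta_k(y)\log\frac{f(x-y)}{\av f{B-y}}\,dy\,dx\le1 .
\]
This gives $\av{f_k}B\le[f]_{A_\infty,R_0}\lav{f_k}B$ for admissible balls in $\Omega_k$. Moreover $f_k\le\eta_k*f$ and $f_k\to f$ a.e. Hence \eqref{Lambda} holds for $f_k$ on $\Omega_k$, and $f_k\chi_{\Omega_k}\to f$ in $L^1(\Omega)$. By \cite{CNS}, problem \eqref{main.eq} in $\Omega_k$ with density $f_k$ has a convex solution $u_k\in C^\infty(\overline{\Omega_k})$. Stability and uniqueness of Alexandrov solutions give $u_k\to u$ locally uniformly. We may therefore assume that $u$ is smooth and $D^2u>0$.

Let $d_0=\dist(\Omega',\partial\Omega)$, and let $B$ be a ball of radius $d_0/2$ centered in $\Omega'$. Then
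\[
|B|e^{-\Lambda/|B|}\le\mu(B)=|Du(B)|\le c(n)\bigl(\|u\|_{L^\infty}/d_0\bigr)^n .
\]
Together with convexity, this yields $u\le-2h$ in $\Omega'$ for some $h=h(\data)>0$. The Alexandrov maximum principle
\[
|u(x)|^n\le c(n)(\diam\Omega)^{n-1}\dist(x,\partial\Omega)\,\mu(\Omega)
\]
bounds $\|u\|_{L^\infty}$ and keeps $\{u<-h\}$ at a distance $c(\data)$ from $\partial\Omega$. So $|Du|\le c(\data)$ on this set. Finally, replace $(\Omega,u,f)$ by $(\{u<-h\},(u+h)/L,L^{-n}f)$ with $L=L(\data)$ large. The $A_\infty$ constant and the BMO seminorm do not increase, \eqref{Lambda} holds with a controlled constant, and \eqref{norm} holds with $h_0=h/L$.
\end{proof}

From now on $u$ is as in Lemma~\ref{lem.red}. Since $\zeta\le\dist(\cdot,\partial\Omega)$, every ball compactly contained in $B_{\zeta(x)}(x)$ is admissible. For $x\in\Omega$ we write
\[
B^\rho(x):=B_{\rho\zeta(x)}(x),\qquad\bar\rho:=\frac1{100n}.
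\]

\begin{lem}\label{lem.weight}
Let $B=B^\rho(x)$ with $0<\rho\le\bar\rho$.
\begin{enumerate}[(a)]
\item If $[f]_{A_\infty,R_0}\le K$, there are $c,\sigma,N>0$, depending only on $n$ and $K$, such that for measurable $E\subset B$,
\[
\mu(5B)\le c\mu(B),\qquad
\mu(B^{\bar\rho}(x))\le c\rho^{-N}\mu(B),\qquad
\mu(E)\le c\Bigl(\frac{|E|}{|B|}\Bigr)^\sigma\mu(B).
\]
\item There are $\gamma,c>0$, depending only on $n$, such that $[\log f]_{\mathrm{BMO}_{R_0}}\le\delta\le\gamma$ implies
\[
\fint_{5B}\bigl|\log f-\av{\log f}{5B}\bigr|^{2n}dx\le c\delta^{2n},\qquad
\av{f^2}{5B}^{1/2}\le c\av fB,\qquad
\av fB\av{f^{-1}}B\le c .
\]
\end{enumerate}
\end{lem}

\begin{proof}
These facts are classical. For (a), let $B'$ be admissible and $E\subset B'$. Jensen's inequality on $E$ and on $B'\setminus E$ gives $\mu(E)\ge(2K)^{-|B'|/|E|}\mu(B')$. The first bound follows, and the second is obtained by iteration. It also follows that $\mu(E)\ge c\mu(Q)$ whenever $E\subset Q$ and $|E|\ge|Q|/2$, for every subcube $Q$ of a cube circumscribed about $B$. This implies the third bound \cite{CF}. Part (b) follows from the John--Nirenberg inequality; see \cite[Section 2]{BDGP} or \cite[Section 2]{BLY}.
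\end{proof}

Next we consider the averages $m_x(s):=\fint_{B_1}u(x+s\xi)\,d\xi$ for $0\le s<\zeta(x)$. The function $m_x$ is convex, and $0\le m_x'\le1$. The divergence theorem gives
\begin{equation}\label{EPD}
m_x'(s)=\frac s2\fint_{B_1}(1-|\xi|^2)\Delta u(x+s\xi)\,d\xi,\qquad
m_x''(s)+\frac{n+1}s\,m_x'(s)=\fint_{B_s(x)}\Delta u\,dy .
\end{equation}
The second identity is obtained by differentiating $s^{n+1}m_x'(s)$. Our comparison functions are
\[
U_\rho(x):=m_x(\rho\zeta(x))=\fint_{B^\rho(x)}u\,dy,\qquad0\le\rho\le\tfrac12 .
\]
They are smooth in $(x,\rho)$ up to $\partial\Omega$, and $0\le U_\rho-u\le\rho\zeta$.

\begin{lem}\label{lem.U}
Let $0<\rho\le\frac12$. Then $D^2U_\rho=A_\rho-\rho\tau D^2u$ in $\Omega$, where $0\le\tau\le1$ and $A_\rho$ is positive definite. With $H=\av{D^2u}{B^\rho(x)}$, we have
\begin{equation}\label{A.bounds}
\begin{gathered}
\det A_\rho(x)\ge(1-\rho)^2\lav f{B^\rho(x)},\qquad
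\tr A_\rho(x)\le(1+\rho)^2\tr H,\\
A_\rho(x)\le2H+2\rho^2(\tr H)I .
\end{gathered}
\end{equation}
\end{lem}

\begin{proof}
Differentiate $U_\rho(x)=\fint_{B_1}u(x+\rho\zeta(x)\xi)\,d\xi$ twice and use $D^2\zeta=-D^2u$. This gives the identity with $\tau=m_x'(\rho\zeta(x))$ and
\[
A_\rho(x)=\fint_{B_1}J_\xi^T\,D^2u(x+\rho\zeta(x)\xi)\,J_\xi\,d\xi,\qquad J_\xi=I+\rho\,\xi\otimes D\zeta(x).
\]
We have $|J_\xi-I|\le\rho$ and $\det J_\xi\ge1-\rho$. The first bound follows from the concavity of $\log\det$. The second follows from $|J_\xi|\le1+\rho$, and the third from the Cauchy--Schwarz inequality.
\end{proof}

We also need an inequality for determinants.

\begin{lem}\label{lem.det}
If $M,A,B$ are symmetric matrices with $M\ge0$ and $A,B>0$, then
\[
\det(M+A)\ge\frac{\det A}{\det(A+B)}\,\det(M+B).
\]
\end{lem}

\begin{proof}
Since $A^{-1}\ge(A+B)^{-1}$,
\[
\frac{\det(M+A)}{\det A}=\det\bigl(I+M^{\frac12}A^{-1}M^{\frac12}\bigr)
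\ge\det\bigl(I+M^{\frac12}(A+B)^{-1}M^{\frac12}\bigr)=\frac{\det(M+A+B)}{\det(A+B)} .
\]
It remains to use $\det(M+A+B)\ge\det(M+B)$.
\end{proof}

The last lemma is the usual Alexandrov--Bakelman--Pucci area estimate; see \cite[Chapter 3]{CC}. It holds because the gradient of a semiconcave function is locally Lipschitz on the lower contact set.

\begin{lem}\label{lem.ABP}
Let $\Phi$ be semiconcave on $\overline\Omega$ and let $E\subset\Omega$ be open. Let $\mathcal C$ be the set of points of $E$ at which an affine function touches $\Phi$ from below in $\overline\Omega$. Then $\Phi$ is differentiable at every point of $\mathcal C$, it is twice differentiable with $D^2\Phi\ge0$ at a.e.\ point of $\mathcal C$, and
\[
|D\Phi(\mathcal C)|\le\int_{\mathcal C}\det D^2\Phi\,dx .
\]
\end{lem}

\section{Proof of Theorem~\ref{thm.A}}

In this section constants depend only on $n$ and $K$, unless stated otherwise. We estimate
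\[
z_\rho:=\frac{U_\rho-u}\rho .
\]
By the convexity of $m_x$, this quantity is nondecreasing in $\rho$, and $0\le z_\rho\le\zeta\le1$. Fix $\lambda>0$ and $0<\rho\le\e\le\bar\rho$, and set
\[
\Gamma:=\{x\in\Omega:\ z_\rho(x)>\lambda,\ \ z_{8\rho}(x)\le(1+\e)\lambda\}.
\]
Near a point of $\Gamma$ the graph of $u$ is close to a cone. We show that $\Gamma$ occupies a small part of each ball $B^\rho(x)$ with $x\in\Gamma$, whereas a slightly larger super-level set of $z_\rho$ carries as much mass as the union of these balls. This forces $z_\rho$ to decay.

\medskip\noindent\textbf{Step 1: Rescaling at a point of $\Gamma$.}
Let $x\in\Gamma$, $r=\rho\zeta(x)$ and $B=B_r(x)$. Define
\[
v(y):=\frac{u(x+ry)-u(x)-b\cdot y}{\lambda\rho},\qquad y\in\overline{B_8},
\]
where $b\in\R^n$ is chosen so that $\av{Dv}{B_4}=0$. The function $g(s):=\av v{B_s}=s\,z_{s\rho}(x)/\lambda$ is convex, and
\begin{equation}\label{g}
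g(0)=0,\qquad s<g(s)\le(1+\e)s\quad\text{for }1\le s\le8 .
\end{equation}
Let $e(z):=z\cdot Dv(z)-v(z)$. This is nonnegative because $v$ is convex and $v(0)=0$. By \eqref{g},
\begin{equation}\label{e}
\av e{B_4}=4g'(4)-g(4)\le g(8)-2g(4)\le8\e .
\end{equation}

Convexity gives $Dv(z)\cdot y\le v(y)+e(z)$ for $y,z\in B_8$. Averaging over $z\in B_4$, we obtain $v\ge-8\e$. As $Dv\cdot y$ has mean zero on $B_4$, we also obtain
\[
\fint_{B_4}|Dv(z)\cdot y|\,dz=2\fint_{B_4}(Dv(z)\cdot y)_+\,dz\le2\bigl(v(y)+16\e\bigr).
\]
Fix $\eta\in C_c^\infty(B_4)$ with $0\le\eta\le1$ and $\eta=1$ on $B_3$, and put $P:=\int\eta D^2v\,dz$. Integration by parts yields
\begin{equation}\label{Py}
|Py|\le c\bigl(v(y)+16\e\bigr)\qquad\text{for }y\in B_8 .
\end{equation}
From $v\ge-8\e$ and $g(8)\le16$ we get $\|v\|_{L^1(B_8)}\le c$. Therefore, by convexity,
\begin{equation}\label{trP}
|Dv|\le c\ \text{ in }B_4,\qquad\int_{B_3}\Delta v\,dz\le\tr P\le c .
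\end{equation}
Finally, $\av{Dv}{B_s}=n\fint_{\partial B_1}s^{-1}v(s\theta)\,\theta\,d\theta$ and $\frac d{ds}\bigl(s^{-1}v(s\theta)\bigr)=s^{-2}e(s\theta)$. Integrating over $1\le s\le4$ and using \eqref{e}, we find
\begin{equation}\label{slope}
|\av{Dv}{B_1}|\le c\e .
\end{equation}

For $y\in B_1$, the ball $B^\rho(x+ry)$ corresponds in the new variables to $B_{s(y)}(y)\subset B_3$, where $s(y)=\zeta(x+ry)/\zeta(x)$ and $|s(y)-1|\le\rho$.

\medskip\noindent\textbf{Step 2: The set $\Gamma$ is thin.}
We claim that
\begin{equation}\label{thin}
\mu(\Gamma\cap B)\le c\e^\sigma\mu(B).
\end{equation}
Let $y\in B_1$ with $x+ry\in\Gamma$, and let $\tilde g$ be the function $g$ associated with this point. By convexity and \eqref{g},
\[
\tilde g(s)\ge(2-s)\tilde g(1)-(1-s)\tilde g(2)\ge s-2\e\qquad\text{for }0\le s\le1 .
\]
Take $s=4\e$ and $\varrho=4\e s(y)\le8\e$. The first formula in \eqref{EPD}, applied to $v$, gives
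\[
2\e\le\av v{B_\varrho(y)}-v(y)\le\frac{\varrho^2}4\,\mathcal M(\chi_{B_3}\Delta v)(y).
\]
Thus $\mathcal M(\chi_{B_3}\Delta v)(y)\ge1/(8\e)$. The weak $(1,1)$ inequality and \eqref{trP} give $|\Gamma\cap B|\le c\e|B|$. Now \eqref{thin} follows from Lemma~\ref{lem.weight}(a).

\medskip\noindent\textbf{Step 3: A lower bound for the mass.}
We claim that there is $c_1=c_1(n)$ such that $G:=\{z_\rho>(1-c_1\e)\lambda\}$ satisfies
\begin{equation}\label{mass}
\mu(B)\le c\int_{G\cap B}\det(D^2u+A_\rho)\,dx .
\end{equation}

Let $S:=\{y\in B_1:v(y)\le18\e\}$. The function $y\mapsto\av v{B_1(y)}$ is convex. Its value at the origin is $g(1)>1$, and its gradient there is bounded by \eqref{slope}. Hence, for $y\in S$, \eqref{trP} gives
\[
\frac{z_\rho(x+ry)}\lambda=\av v{B_{s(y)}(y)}-v(y)\ge\av v{B_1(y)}-c\rho-18\e>1-c_1\e .
\]
So $x+rS\subset G\cap B$.

Next let $p=\beta(P+\e I)\xi$ with $|\xi|\le1$. If $\beta=\beta(n)>0$ is small, then \eqref{Py} gives $p\cdot y\le\frac12v(y)+9\e$ for $|y|\le1$. Let $y$ minimize $v(y)+16\e|y|^2-p\cdot y$ over $\overline{B_1}$. The minimum is at most $0$, so
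\[
\tfrac12v(y)+16\e|y|^2\le9\e .
\]
It follows that $v(y)\le18\e$. Since $v\ge-8\e$, it also follows that $16|y|^2\le13$. Thus $y\in S$ and $p=Dv(y)+32\e y$. By the area formula,
\begin{equation}\label{area}
\det(P+\e I)\le c\int_S\det(D^2v+32\e I)\,dy .
\end{equation}

Put $a=r^2/(\lambda\rho)$ and $\tilde A(y)=aA_\rho(x+ry)$, so that $D^2v(y)=aD^2u(x+ry)$. Let $y\in B_1$ and $B'=B^\rho(x+ry)$. Then $B\subset5B'$ and the two radii are comparable. The first bound in \eqref{A.bounds}, the $A_\infty$ condition and Lemma~\ref{lem.weight}(a) give
\[
a^n\av fB\le ca^n\av f{B'}\le ca^n\lav f{B'}\le c\det\tilde A(y).
\]
The third bound in \eqref{A.bounds}, together with \eqref{trP} and $\rho\le\e$, gives $\tilde A(y)+32\e I\le c(P+\e I)$. Lemma~\ref{lem.det}, applied to the matrices $D^2v$, $\tilde A$ and $32\e I$, now shows that
\[
\frac{a^n\av fB}{\det(P+\e I)}\,\det(D^2v+32\e I)\le c\det(D^2v+\tilde A)\qquad\text{in }B_1 .
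\]
We integrate over $S$, use \eqref{area}, and return to the original variables. This proves \eqref{mass}.

\medskip\noindent\textbf{Step 4: Comparison on the super-level set.}
Assume that $c_1\e\le\frac12$. Then $G\Subset\Omega$, because $z_\rho\le\zeta$. Let $V:=U_\rho+2u-(1-c_1\e)\lambda\rho$, so that $G=\{V>3u\}$. By Lemma~\ref{lem.U}, $D^2V\ge D^2u+A_\rho>0$.

If $\ell$ is the tangent plane of $V$ at a point of $G$, then $3u-\ell$ is negative at that point and nonnegative outside $G$. Its minimum is therefore attained in $G$. This shows that $DV(G)\subset3Du(G)$, and hence
\begin{equation}\label{comp}
\int_G\det(D^2u+A_\rho)\,dx\le|DV(G)|\le3^n\mu(G).
\end{equation}

By the Besicovitch theorem, $\Gamma$ is covered by countably many balls $B^\rho(x_i)$, $x_i\in\Gamma$, with overlap at most $c(n)$. Summing \eqref{thin} and \eqref{mass} over these balls and using \eqref{comp}, we get $\mu(\Gamma)\le c_2\e^\sigma\mu(G)$. Consequently, for every $\lambda>0$,
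\begin{equation}\label{level.A}
\mu(\{z_\rho>\lambda\})\le\mu(\{z_{8\rho}>(1+\e)\lambda\})+c_2\e^\sigma\mu(\{z_\rho>(1-c_1\e)\lambda\}).
\end{equation}

\medskip\noindent\textbf{Step 5: Iteration.}
Let $N$ be as in Lemma~\ref{lem.weight}(a). Choose $k\ge1$ with $2^{1-k}\le8^{-N-1}$. Then choose $\e\le\min\{\bar\rho,1/(2c_1)\}$ with $c_2\e^\sigma4^{c_1k}\le\frac12$. Put
\[
m:=\frac k\e,\qquad \mathcal I(\rho):=\int_\Omega z_\rho^m\,d\mu\le\mu(\Omega).
\]
Note that $(1+\e)^{-m}\le2^{-k}$ and $(1-c_1\e)^{-m}\le4^{c_1k}$. Multiplying \eqref{level.A} by $m\lambda^{m-1}$ and integrating in $\lambda$, we obtain $\mathcal I(\rho)\le2^{-k}\mathcal I(8\rho)+\frac12\mathcal I(\rho)$. Thus $\mathcal I(\rho)\le8^{-N-1}\mathcal I(8\rho)$ for $\rho\le\e$, and by iteration
\begin{equation}\label{decay}
\mathcal I(\rho)\le c\rho^{N+1}\mu(\Omega)\qquad\text{for }0<\rho\le\e .
\end{equation}

From here on constants also depend on $\data$ and $h_0$. Let $x\in\Omega'$, $\rho\le\e/4$ and $y\in B^\rho(x)$. Denote by $\ell_y$ the tangent plane of $u$ at $y$. Since $u\ge\ell_y$ and $B^\rho(x)\subset B^{4\rho}(y)$,
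\[
\rho z_\rho(x)\le\av{u-\ell_y}{B^\rho(x)}\le c\av{u-\ell_y}{B^{4\rho}(y)}=4c\rho z_{4\rho}(y).
\]
Hence $z_\rho(x)^m\mu(B^\rho(x))\le c\,\mathcal I(4\rho)$. By \eqref{Lambda} and Jensen's inequality, $\mu(B^{\bar\rho}(x))$ is bounded from below. So Lemma~\ref{lem.weight}(a) gives $\rho^N\le c\mu(B^\rho(x))$. With \eqref{decay}, we conclude that $z_\rho(x)\le c\rho^\alpha$, where $\alpha:=1/m$ depends only on $n$ and $K$. In other words,
\[
\av{u-\ell_x}{B_r(x)}\le cr^{1+\alpha}\qquad\text{for }x\in\Omega',\quad 0<r\le\e h_0/4 .
\]
The function $u-\ell_x$ is convex and nonnegative, so $|Du-Du(x)|\le cr^\alpha$ in $B_{r/2}(x)$. Together with $|Du|\le1$, this proves Theorem~\ref{thm.A}. \qed

\section{Exit radius and comparison estimates}

In this section and the next, constants depend only on $n$, unless stated otherwise. Let $q\ge4$, and let $\kappa_1\le\min\{\bar\rho,\gamma\}$ be a positive constant to be fixed later. We set
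\[
t:=\frac1q,\qquad\delta:=\frac{\kappa_1}q,\qquad\lambda_0:=\frac{2(n+2)}\delta,\qquad W:=\zeta^2\Delta u,
\]
and assume that $[\log f]_{\mathrm{BMO}_{R_0}}\le\delta$.

\subsection{The exit radius}
For $\lambda\ge\lambda_0$ define
\[
Z(x):=\max_{0\le\rho\le\delta}\Bigl\{U_\rho(x)-u(x)-\frac{\lambda\rho^2}{2(n+2)}\Bigr\}\ge0,\qquad E_\lambda:=\{x\in\Omega:Z(x)>0\}.
\]
For $x\in E_\lambda$, let $\rho(x)$ be the largest maximizer. This is an upper semicontinuous function of $x$. We write $B_x:=B^{\rho(x)}(x)$.

\begin{lem}\label{lem.exit}
We have $\{W>\lambda\}\subset E_\lambda\Subset\Omega$. For $x\in E_\lambda$ we have $0<\rho(x)<\delta$ and
\begin{equation}\label{exit}
\zeta(x)^2\av{\Delta u}{B_x}\le\lambda=\zeta(x)^2\fint_{B_1}\frac{n+2}2(1-|\xi|^2)\,\Delta u\bigl(x+\rho(x)\zeta(x)\xi\bigr)\,d\xi .
\end{equation}
\end{lem}

\begin{proof}
The kernel $\frac{n+2}2(1-|\xi|^2)$ has mean one on $B_1$. By \eqref{EPD},
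\[
U_\rho(x)-u(x)=\frac{\rho^2\bigl(W(x)+o(1)\bigr)}{2(n+2)}\quad\text{as }\rho\to0,\qquad
U_\rho-u\le\frac{\rho^2\zeta^2\sup_\Omega\Delta u}{2(n+2)} .
\]
This gives the two inclusions. The expression defining $Z$ vanishes at $\rho=0$. It is nonpositive at $\rho=\delta$, because $U_\delta-u\le\delta$ and $\lambda\ge\lambda_0$. So the maximum is interior when $x\in E_\lambda$. With $r=\rho(x)\zeta(x)$, the first and second order conditions read
\[
\zeta(x)^2\,\frac{m_x'(r)}r=\frac\lambda{n+2},\qquad\zeta(x)^2m_x''(r)\le\frac\lambda{n+2}.
\]
Inserting them into \eqref{EPD} gives \eqref{exit}.
\end{proof}

\subsection{Comparison estimate}
The error made by freezing $f$ at its logarithmic mean on $B_x$ is measured by
\[
\omega(x):=\bigl|\log f(x)-\av{\log f}{B_x}\bigr|,\qquad\theta(x):=\frac{2\delta+\omega(x)}t,\qquad x\in E_\lambda .
\]

\begin{lem}\label{lem.comp}
For every $\lambda\ge\lambda_0$,
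\begin{equation}\label{comp.B}
\mu\bigl(\{W>e^{(2n+4)t}\lambda\}\bigr)\le c\int_{E_\lambda}(\theta+\theta^n)\,d\mu .
\end{equation}
\end{lem}

\begin{proof}
The function $\Phi:=tu-Z$ is a minimum of functions with uniformly bounded $C^2$ norms, so it is semiconcave. Let $\mathcal C\subset E_\lambda$ be its contact set, as in Lemma~\ref{lem.ABP}.

Let $\ell$ be the tangent plane of $u$ at a point of $E_\lambda$. Then $\Phi-t\ell$ is negative at that point and nonnegative outside $E_\lambda$. Its minimum is therefore attained at a point of $\mathcal C$. Thus $tDu(E_\lambda)\subset D\Phi(\mathcal C)$, and
\begin{equation}\label{abp}
t^n\mu(E_\lambda)\le\int_{\mathcal C}\det D^2\Phi\,dx .
\end{equation}

Let $x\in\mathcal C$ be a point of twice differentiability of $\Phi$. Put $\rho=\rho(x)$, $A=A_\rho(x)$ and $M=D^2u(x)$. With $\rho$ held fixed, the smooth function $(1+t)u-U_\rho+\frac{\lambda\rho^2}{2(n+2)}$ touches $\Phi$ from above at $x$. Lemma~\ref{lem.U} gives
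\begin{equation}\label{contact}
0\le D^2\Phi(x)\le(1+t+\delta)M-A,\qquad\det A\ge(1-\delta)^2e^{-\omega(x)}f(x).
\end{equation}
In particular $(\det A)^{1/n}\ge(1-\delta-\omega)f^{1/n}$ at $x$. By Minkowski's determinant inequality,
\[
(\det D^2\Phi)^{1/n}\le(1+t+\delta)f^{1/n}-(\det A)^{1/n}\le t(1+\theta)f^{1/n}.
\]
So \eqref{abp} yields $\mu(E_\lambda)\le\int_{\mathcal C}(1+\theta)^n\,d\mu$, and therefore
\begin{equation}\label{noncontact}
\mu(E_\lambda\setminus\mathcal C)\le\int_{\mathcal C}\bigl((1+\theta)^n-1\bigr)\,d\mu\le c\int_{E_\lambda}(\theta+\theta^n)\,d\mu .
\end{equation}

Suppose in addition that $\theta(x)\le1$, so that $\omega(x)\le t$ and $\delta\le t\le\frac14$. By \eqref{contact}, the eigenvalues of $M^{-1/2}AM^{-1/2}$ are at most $1+2t$, and their product is at least $(1-t)^2e^{-t}\ge e^{-4t}$. Each of them is therefore at least $e^{-(2n+2)t}$. That is, $M\le e^{(2n+2)t}A$. Taking traces and using \eqref{A.bounds} and \eqref{exit}, we get
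\[
W(x)\le e^{(2n+2)t}(1+t)^2\,\zeta(x)^2\av{\Delta u}{B_x}\le e^{(2n+4)t}\lambda .
\]
Up to a null set, $\{W>e^{(2n+4)t}\lambda\}$ is thus contained in $(E_\lambda\setminus\mathcal C)\cup\{x\in E_\lambda:\theta(x)>1\}$. Now \eqref{comp.B} follows from \eqref{noncontact} and Chebyshev's inequality.
\end{proof}

\section{Proof of Theorem~\ref{thm.B}}

We keep the notation of Section~4. It is essential that the constants below do not depend on $q$.

\subsection{Covering argument}
Fix $\lambda\ge\lambda_0$. By the Vitali lemma there are countably many pairwise disjoint balls $B^i:=B_{x_i}$, $x_i\in E_\lambda$, such that the sets
\[
E^i:=\{x\in E_\lambda:B_x\subset5B^i\}
\]
cover $E_\lambda$.

\begin{lem}\label{lem.cover}
There are constants $c,c_3>0$, depending only on $n$, such that for every $i$,
\begin{align}
\int_{E^i}(\theta+\theta^n)\,d\mu&\le c\kappa_1\mu(B^i),\label{cov1}\\
\lambda^{q/2}\mu(B^i)&\le c_3\int_{B^i\cap\{c_3W^{q/2}>\lambda^{q/2}\}}W^{q/2}\,d\mu .\label{cov2}
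\end{align}
\end{lem}

\begin{proof}
On $E^i$ we have $\omega\le2\mathcal M\bigl(\chi_{5B^i}|\log f-\av{\log f}{5B^i}|\bigr)$. The maximal theorem and Lemma~\ref{lem.weight}(b) give
\[
\int_{E^i}\theta^{2n}\,dx\le c(\delta/t)^{2n}|B^i|=c\kappa_1^{2n}|B^i| .
\]
Since $E^i\subset5B^i$ and $\kappa_1\le1$, H\"older's inequality and Lemma~\ref{lem.weight}(b) yield
\[
\int_{E^i}(\theta+\theta^n)f\,dx\le c\kappa_1|B^i|\,\av{f^2}{5B^i}^{1/2}\le c\kappa_1\mu(B^i).
\]
This is \eqref{cov1}.

On $B^i$ we have $\zeta\ge(1-\delta)\zeta(x_i)$, and $(1-\delta)^{-q/2}\le e$ because $\delta q\le1$. The kernel in \eqref{exit} has mean one and is bounded by $\frac{n+2}2$. We apply Jensen's inequality with the exponent $q/4\ge1$ to the equality in \eqref{exit}, and then use H\"older's inequality and Lemma~\ref{lem.weight}(b):
\[
\lambda^{q/4}\le c\av{W^{q/4}}{B^i}\le c\av{W^{q/2}f}{B^i}^{1/2}\av{f^{-1}}{B^i}^{1/2}
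\le c\Bigl(\frac1{\mu(B^i)}\int_{B^i}W^{q/2}\,d\mu\Bigr)^{1/2}.
\]
Hence $\lambda^{q/2}\mu(B^i)\le\frac12c_3\int_{B^i}W^{q/2}\,d\mu$ for some $c_3=c_3(n)$. The set where $c_3W^{q/2}\le\lambda^{q/2}$ contributes at most $\frac12\lambda^{q/2}\mu(B^i)$ to the right-hand side. Absorbing this term gives \eqref{cov2}.
\end{proof}

\subsection{Estimates on super-level sets}
We combine Lemmas~\ref{lem.comp} and~\ref{lem.cover} and sum over the disjoint balls. For every $\lambda\ge\lambda_0$, this gives
\[
\mu\bigl(\{W>e^{(2n+4)/q}\lambda\}\bigr)\le c\kappa_1\lambda^{-q/2}\int_{\{c_3W^{q/2}>\lambda^{q/2}\}}W^{q/2}\,d\mu .
\]
Multiply by $q\lambda^{q-1}$ and integrate over $(\lambda_0,\infty)$. By Fubini's theorem,
\[
e^{-(2n+4)}\int_\Omega W^q\,d\mu-\lambda_0^q\,\mu(\Omega)\le2cc_3\kappa_1\int_\Omega W^q\,d\mu .
\]
The integrals are finite because $u$ is smooth on $\overline\Omega$. We now fix $\kappa_1=\kappa_1(n)$ so small that $2cc_3\kappa_1\le\frac12e^{-(2n+4)}$. Recalling that $\lambda_0=2(n+2)q/\kappa_1$, we arrive at
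\begin{equation}\label{weighted}
\Bigl(\frac1{\mu(\Omega)}\int_\Omega(u^2\Delta u)^q\,d\mu\Bigr)^{1/q}\le c(n)\,q
\qquad\text{if }q\ge4\text{ and }[\log f]_{\mathrm{BMO}_{R_0}}\le\frac{\kappa_1}q .
\end{equation}

\subsection{Proof of the $W^{2,q}$ estimate}
Set $\kappa:=\kappa_1/4$. Let $1<q<\infty$ and $[\log f]_{\mathrm{BMO}_{R_0}}\le\kappa/q$. Then \eqref{weighted} holds with the exponent $4q$.

Cover $\Omega'$ by a controlled number of balls $B$ of radius $\bar\rho h_0$ centered in $\Omega'$. On each of them, Lemma~\ref{lem.weight}(b), Jensen's inequality and \eqref{Lambda} give $\av{f^{-1}}B\le c/\av fB\le ce^{\Lambda/|B|}$. Since $|D^2u|\le\Delta u$ and $\zeta\ge h_0$ in $\Omega'$,
\[
\int_{\Omega'}|D^2u|^q\,dx\le h_0^{-2q}\Bigl(\int_\Omega W^{4q}\,d\mu\Bigr)^{\frac14}\mu(\Omega)^{\frac14}\Bigl(\int_{\Omega'}f^{-1}\,dx\Bigr)^{\frac12}\le c(q,\data,h_0).
\]
The lower order terms are bounded by \eqref{norm}. In view of Lemma~\ref{lem.red}, Theorem~\ref{thm.B} is proved. \qed

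\begin{proof}[Proof of Corollary~\ref{coro}]
(a) Apply Theorem~\ref{thm.B} to $u+h$ on $\{u<-h\}\Subset\Omega$, with $R_0$ small in terms of $q$ and $h$.

(b) Let $f$ and $g$ be the source and target densities, extended periodically. By \cite{CE}, the optimal map is induced by $Du$, where $u$ is convex on $\R^n$, $u-|x|^2/2$ is periodic, and $Du$ pushes $f\,dx$ forward to $g\,dx$. Almost every slope belongs to $\partial u(x)$ for exactly one $x$. Hence $\int_{\partial u(E)}g\,dy=\int_Ef\,dx$ for Borel sets $E$. The Monge--Amp\`ere measure of $u$ therefore has a density comparable to $f$, and this density is again in $A_\infty$. The sets $\{u<h\}$ are bounded, so Theorem~\ref{thm.A} applies to $u-h$ on each of them.

(c) Place the origin in the interior of the body, and let $u$ be the restriction of the support function to a tangent hyperplane of the sphere. Then $u$ is convex and has bounded sublevel sets. Its Monge--Amp\`ere density is the given density, composed with the radial projection and multiplied by a smooth positive function. These operations preserve the class $A_\infty$ locally, so Theorem~\ref{thm.A} applies. Finally, a convex body with a differentiable support function is strictly convex.
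\end{proof}

\end{document}
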